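\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}


\title{Hunt's Hypothesis on Lie Groups and Counterexamples to Getoor's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We give a necessary condition, in terms of the symbol, for a L\'{e}vy process on a Lie group to satisfy Hunt's hypothesis (H) that semipolar sets are polar. On Euclidean space it is a converse to the theorems of Kanda, Forst and Rao, up to a power of a logarithm. It shows that Getoor's conjecture is false: (H) fails for some subordinators without drift, and for some real L\'{e}vy processes of unbounded variation, even with smooth transition densities. Moreover (H) is not preserved by products. We also prove that the conjecture is true on the line for unimodal L\'{e}vy measures, and we determine the left invariant diffusions that satisfy (H).
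\end{abstract}

\section{Introduction}

In 1956, Hunt \cite{Hu} classified the generators of L\'{e}vy processes on a Lie group. Applebaum and Le Ngan \cite{AL}, extending work of Courr\`{e}ge, showed that up to killing these are the left invariant operators that satisfy the positive maximum principle, and they computed the symbols of such operators on compact groups. Here we use the symbol to study a second maximum principle, that of Maria and Frostman, which says that a bounded potential never exceeds its supremum over the support of its measure. Unlike the first principle, this one can fail, as it does for the heat operator. Under the usual duality assumptions it is equivalent \cite{BG2} to a hypothesis introduced by Hunt in \cite{Hu3}:
$$ \mbox{(H)} \qquad \mbox{every semipolar set is polar.} $$
This is the property that allows the classical theory of energy and of the Dirichlet problem to be carried over to a non--symmetric process.

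Getoor conjectured that essentially all L\'{e}vy processes satisfy (H), the exceptions being extremely asymmetric ones such as uniform motion (see \cite{GR, Rao, HS1}). On the line, the known exceptions are the processes of bounded variation with non--zero drift, and the natural precise form of the conjecture is that there are no others. The basic test case is a subordinator without drift \cite{HS1, HSZ}.

Most of the work on this problem has produced sufficient conditions. Let $\psi$ be the characteristic exponent of a process on $\Rd$ that has resolvent densities. Kanda \cite{Kan} and Forst \cite{For} obtained (H) from the sector condition $|\im \psi| \leq C(1 + \re \psi)$, and Silverstein \cite{Sil} extended this to Dirichlet forms. Rao \cite{Rao} allowed $C$ to grow slowly, for instance like $\log(2 + \re\psi)$. Glover and Rao \cite{GR} treated subordination by stable subordinators. Further criteria are due to Hu, Sun and Zhang \cite{HS1, HSZ, HS2}, and in \cite{HS2} it is asked whether (H) passes to sums of independent processes. The obstructions to (H) that we know of in this literature all come from a drift in some projection of the process.

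Our main result, Theorem \ref{main}, is a general obstruction which holds on every Lie group and needs neither a drift nor densities. It says that (H) fails as soon as the symbol has, at every scale, an approximate eigenvalue that is close enough to the imaginary axis. On $\Rd$ this can be expressed through the numbers
\begin{equation} \label{ak}
a_{k} = \inf\left\{ \frac{\re \psi(\xi)}{|\psi(\xi)|} : 2^{k} < |\psi(\xi)| \leq 2^{k+1} \right\}, \qquad k \geq 0,
\end{equation}
where the infimum of the empty set is taken to be $1$. We prove that
$$ \sum_{k} \sqrt{a_{k}} < \infty \ \Longrightarrow\ \mbox{(H) fails}, \qquad\quad \sum_{k} a_{k} = \infty \ \Longrightarrow\ \mbox{(H) holds}. $$
The second implication assumes resolvent densities, and is deduced from a theorem of Rao. We do not decide the cases that lie between these two conditions. The first implication disproves Getoor's conjecture. For example, (H) fails for the subordinator without drift whose L\'{e}vy measure is
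\begin{equation} \label{explicit}
\nu_{0} = \sum_{k=1}^{\infty} r_{k}^{-7/8}\, \delta_{r_{k}}, \qquad r_{k} = 2^{-4^{k}}.
\end{equation}

The idea is that an approximate eigenvector with eigenvalue $i\lambda$ provides a {\it clock}. This is a function of position which advances along the paths at nearly unit speed, modulo $2\pi/\lambda$. Different clocks may be quite unrelated to each other. Nevertheless each one can be used to correct the reading of its predecessor, and in the limit we obtain a function whose zero set is visited exactly once with positive probability. This is reminiscent of phase unwrapping, and of the Venetian blind construction in geometric measure theory. We also borrow two familiar devices from the theory of metric embeddings, namely Gaussian projections and randomly shifted grids.

Section 2 collects the definitions, and Section 3 contains the proof of the main theorem. In Section 4 we work on Euclidean space, where we find a class of processes for which Getoor's conjecture is true and then construct the counterexamples. Section 5 gives applications to jump processes and diffusions on general Lie groups.

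\vspace{5pt}

{\bf Notation.} We write $G$ for a second countable Lie group, $e$ for its neutral element and $\g$ for its Lie algebra, whose elements act as left invariant vector fields. The space $L^{2}(G)$ is formed with a right Haar measure. Inner products are linear in the first variable. For $p > 0$, the distance from $s \in \R/p\Z$ to zero is $|s|_{p}$. We write $f \asymp g$ when $f/g$ lies between two positive constants. Probability spaces are completed, so that suprema of jointly measurable processes are measurable.

\section{L\'{e}vy Processes, Symbols and Semipolar Sets}

Let $(Y_{t})_{t \geq 0}$ be a c\`{a}dl\`{a}g L\'{e}vy process in $G$ with $Y_{0} = e$. So $Y_{s}^{-1}Y_{s+t}$ is independent of the past up to time $s$, and has the same law $\rho_{t}$ as $Y_{t}$. The process started at $x$ is $Z_{t} = xY_{t}$, and its law is $\Pb^{x}$. This is a Feller process. By Hunt's theorem \cite{Hu, Liao}, its generator acts on $C_{c}^{\infty}(G)$ by
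\begin{eqnarray} \label{hunt}
Af(x) & = & \sum_{i} b_{i}X_{i}f(x) + \sum_{i,j} a_{ij}X_{i}X_{j}f(x) \nonumber \\
& + & \int_{G}\Big(f(xy) - f(x) - \sum_{i} x_{i}(y)X_{i}f(x)\Big)\nu(dy),
\end{eqnarray}
where the $X_{i}$ form a basis of $\g$, the $x_{i}$ are canonical co--ordinates cut off away from $e$, and $\nu$ is the L\'{e}vy measure.

If $U$ is a strongly continuous unitary representation of $G$, then $U(\rho_{t}) = \E U(Y_{t})$ is a strongly continuous contraction semigroup. We call its generator $j_{A}(U)$ the {\it symbol} of $A$ at $U$. The smooth vectors form a core, and on them $j_{A}(U)$ is given by (\ref{hunt}) with $X_{i}$ replaced by $dU(X_{i})$ and translation by $y$ replaced by $U(y)$ (see \cite{Duf}). For an irreducible representation of a compact group this is the matrix symbol of \cite{AL}. For the right regular representation on $L^{2}(G)$ it agrees with $A$ on $C_{c}^{\infty}(G)$. For $\lambda > 0$ define
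$$ \Delta(\lambda) = \inf \|j_{A}(U)v - i\lambda v\|, $$
the infimum being over all $U$ and all unit vectors $v$ in the domain of $j_{A}(U)$. When $G = \Rd$ we write $\E e^{i\xi \cdot Y_{t}} = e^{-t\psi(\xi)}$, and by taking $U$ to be a character we get
\begin{equation} \label{char}
\Delta(\lambda) \leq |\psi(\xi) + i\lambda| \qquad \mbox{for all } \xi \in \Rd.
\end{equation}

Our terminology from potential theory is that of \cite{BG}. For a nearly Borel set $F$, let $\sigma_{F} = \inf\{t > 0 : Z_{t} \in F\}$, and let $F^{r}$ be the set of {\it regular} points, i.e.\ those $x$ for which $\Pb^{x}(\sigma_{F} = 0) = 1$. The set $F$ is {\it thin} if $F^{r}$ is empty. A set is {\it semipolar} if it is covered by countably many thin sets. We say that $F$ is {\it polar} if $\Pb^{x}(\sigma_{F} < \infty) = 0$ for all $x$, and {\it essentially polar} if this holds for Haar almost all $x$. We will use the following fact from section II.3 of \cite{BG}: for every Borel set $F$, the set $F \setminus F^{r}$ is nearly Borel and semipolar.

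\section{Clocks and a Necessary Condition for Hunt's Hypothesis}

We begin by turning an approximate eigenvector into a clock. For a character of $\Rd$ we could just take its argument. In general we first project onto a random direction.

\begin{lemma} \label{clock}
Let $\lambda > 0$, $p = 2\pi/\lambda$ and $\epsilon > \Delta(\lambda)$, and let $C \subseteq G$ be compact. There exist a finite dimensional random vector $g$, independent of $Y$, and a Borel mapping $(g,x) \mapsto \theta^{g}(x) \in \R/p\Z$, such that for all $x \in C$ and $t > 0$,
$$ \E \sup_{0 \leq s \leq t} \big|\theta^{g}(xY_{s}) - \theta^{g}(x) - s\big|_{p} \leq 21\, p \sqrt{\epsilon t}. $$
\end{lemma}

\begin{proof}
Choose $U$ and a unit vector $v$ such that $w = j_{A}(U)v - i\lambda v$ has $\|w\| \leq \epsilon$. The set $\{U(x)v : x \in C\}$ is compact, so there is an orthogonal projection $\Pi$ of finite rank with $\|\Pi U(x)v\| \geq 1/2$ for all $x \in C$. Let $g$ be a standard complex Gaussian vector in the range of $\Pi$, and put
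$$ \theta^{g}(x) = \lambda^{-1} \arg \la U(x)v, g \ra, $$
with $\arg 0 = 0$. Since $|\cdot|_{p} \leq p/2$, we may assume that $\epsilon t \leq 1$.

Let $V_{s} = e^{-i\lambda s}U(Y_{s})v$. By independence of increments,
$$ M_{s} = V_{s} - v - \int_{0}^{s} e^{-i\lambda u}U(Y_{u})w\, du $$
is a c\`{a}dl\`{a}g martingale. The integrand has norm at most $\epsilon$, and $\|V_{t}\| = 1$. Hence $\E\|V_{t} - v\|^{2} = 2\re \la v - \E V_{t}, v \ra \leq 2\epsilon t$, and so $(\E\|M_{t}\|^{2})^{1/2} \leq 3\sqrt{\epsilon t}$. Doob's inequality gives
\begin{equation} \label{doob1}
\E \sup_{s \leq t}\|V_{s} - v\| \leq 7\sqrt{\epsilon t}.
\end{equation}

Fix $x \in C$, let $u = \Pi U(x)v$, and write $g = \gamma u/\|u\| + g'$ with $g'$ orthogonal to $u$. Then $\gamma$ is a standard complex Gaussian variable independent of $(g', Y)$, and $\E|\gamma|^{-1} = \sqrt{\pi} < 2$. Also $\E|\la y, g' \ra|^{2} \leq \|y\|^{2}$ for each fixed vector $y$. So by applying Doob's inequality conditionally on $g'$, we obtain
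\begin{equation} \label{doob2}
\E \sup_{s \leq t}|\la U(x)(V_{s} - v), g' \ra| \leq 7\sqrt{\epsilon t}.
\end{equation}
The angle between complex numbers $z$ and $z_{0} \neq 0$ is at most $\pi|z - z_{0}|/|z_{0}|$, whatever argument is assigned to $z = 0$. Since $|\la U(x)v, g \ra| = |\gamma|\,\|u\| \geq |\gamma|/2$, it follows that
\begin{eqnarray*}
\big|\theta^{g}(xY_{s}) - \theta^{g}(x) - s\big|_{p} & \leq & \frac{p}{2}\, \frac{|\la U(x)(V_{s} - v), g \ra|}{|\la U(x)v, g \ra|} \\
& \leq & p\,\|V_{s} - v\| + p\,|\gamma|^{-1}|\la U(x)(V_{s} - v), g' \ra|.
\end{eqnarray*}
Now use (\ref{doob1}) and (\ref{doob2}).
\end{proof}

We can now prove the main result of the paper.

\begin{theorem} \label{main}
Suppose that there are positive numbers $\lambda_{k} \rightarrow \infty$ such that
\begin{equation} \label{cond}
\sup_{k} \frac{\lambda_{k+1}}{\lambda_{k}} < \infty \qquad \mbox{and} \qquad \sum_{k} \left(\frac{\Delta(\lambda_{k})}{\lambda_{k}}\right)^{1/2} < \infty.
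\end{equation}
Then $G$ contains a compact set that is semipolar but not essentially polar. In particular, (H) fails.
\end{theorem}

\begin{proof}
{\it Step 1: the clocks.} After each selected term of the sequence, select the first later term that is at least $100$ times as large. In this way we may assume that the periods $p_{k} = 2\pi/\lambda_{k}$, $k \geq 0$, satisfy
$$ 100\, p_{k+1} \leq p_{k} \leq L\, p_{k+1} $$
for some constant $L$. Choose $\epsilon_{k} > \Delta(\lambda_{k})$ so that the numbers $\eta_{k} = 21\sqrt{\epsilon_{k}Lp_{k}}$ are summable. Discarding finitely many terms, we may also assume that $p_{0} \leq 1$ and
\begin{equation} \label{small}
(102 + 4L)\sum_{k \geq 0}\eta_{k} \leq \frac{1}{200}.
\end{equation}

Let $Z_{t} = Z_{0}Y_{t}$, where $Z_{0}$ is independent of $Y$ and is distributed according to normalised Haar measure on a compact neighbourhood of $e$. Choose a compact set $C$ such that the event $\Omega_{C} = \{Z_{t} \in C \mbox{ for all } t \leq 1\}$ has probability at least $9/10$. For each $k$, apply Lemma \ref{clock} to $\lambda_{k}$, $\epsilon_{k}$ and $C$, and put
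$$ \theta_{k}(x) = \theta_{k}^{g_{k}}(x) + \omega_{k}, $$
where $\omega_{k}$ is uniformly distributed on $\R/p_{k}\Z$. We take $Z$ and all of the $g_{k}$ and $\omega_{k}$ to be independent.

\vspace{5pt}

{\it Step 2: the set.} Put $\tau_{-1} = 0$. For $k \geq 0$ and $x \in G$, let $\tau_{k}(x)$ be the unique real number that represents $\theta_{k}(x)$ and lies in
$$ \big[\tau_{k-1}(x) - p_{k}/2,\ \tau_{k-1}(x) + p_{k}/2\big). $$
These Borel functions converge uniformly to a function $\tau$, and
\begin{equation} \label{tail}
|\tau - \tau_{k}| \leq \frac{1}{2}\sum_{j > k}p_{j} \leq \frac{p_{k}}{100}.
\end{equation}
Define $F = \{x \in G : \tau(x) = 0\}$. This Borel set depends on the clocks, but not on $Z$.

\vspace{5pt}

{\it Step 3: a good event.} Put $T_{0} = 0$. For $k \geq 1$, let $T_{k}$ be the point of the interval $[T_{k-1} + p_{k-1}/16,\ T_{k-1} + 3p_{k-1}/16]$ that is nearest to
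\begin{equation} \label{aim}
T_{k-1} - \tau_{k}(Z_{T_{k-1}}) - p_{k}/8.
\end{equation}
Then $T_{k}$ depends only on $Z$ and on the clocks with indices at most $k$. When the clocks are fixed, it is a stopping time for $Z$. Let $J_{k} = [T_{k}, T_{k} + p_{k}/4]$. For $k \geq 1$, the interval $J_{k}$ lies in the interior of $J_{k-1}$. So these intervals have a single common point $T = \lim_{k} T_{k}$, which is in the interior of $J_{0}$. It is convenient to write $T_{-1} = 0$ and $J_{-1} = J_{0}$.

For $k \geq 0$, we measure the error of the $k$th clock by
$$ D_{k} = \sup_{t \in J_{k-1}} \big|\theta_{k}(Z_{t}) - \theta_{k}(Z_{T_{k-1}}) - (t - T_{k-1})\big|_{p_{k}}. $$
The length of $J_{k-1}$ is at most $Lp_{k}$, and $T_{k-1}$ does not involve $g_{k}$. On $\Omega_{C}$ we have $Z_{T_{k-1}} \in C$. So the strong Markov property at $T_{k-1}$ and Lemma \ref{clock} give
\begin{equation} \label{err}
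\E(D_{k}; \Omega_{C}) \leq \eta_{k}p_{k}.
\end{equation}
For $k \geq 1$, we measure the distance from a tie in the choice of representative by
$$ m_{k} = p_{k}/2 - \big|\tau_{k}(Z_{T_{k-1}}) - \tau_{k-1}(Z_{T_{k-1}})\big|. $$
None of $T_{k-1}$, $\tau_{k-1}$, $D_{k-1}$ and $D_{k}$ depends on $\omega_{k}$. Conditionally on everything other than $\omega_{k}$, the variable $m_{k}$ is therefore uniform on $[0, p_{k}/2]$, and (\ref{err}) yields
\begin{equation} \label{tie}
\Pb(m_{k} \leq 2D_{k-1} + D_{k};\ \Omega_{C}) \leq 4L\eta_{k-1} + 2\eta_{k}.
\end{equation}

Let $\Gamma$ be the event on which $\Omega_{C}$ occurs and
\begin{itemize}
\item[(a)] $|\tau_{0}(Z_{0}) + p_{0}/8| \leq p_{0}/100$,
\item[(b)] $D_{k} \leq p_{k}/100$ for all $k \geq 0$,
\item[(c)] $m_{k} > 2D_{k-1} + D_{k}$ for all $k \geq 1$.
\end{itemize}
Thanks to $\omega_{0}$, the event (a) has probability $1/50$ and is independent of $Z$. By (\ref{err}), Markov's inequality, (\ref{tie}) and (\ref{small}),
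$$ \Pb(\Gamma) \geq \frac{1}{50}\cdot\frac{9}{10} - (102 + 4L)\sum_{k}\eta_{k} > \frac{1}{100}. $$

\vspace{5pt}

{\it Step 4: on $\Gamma$, the only visit to $F$ during $J_{0}$ is at time $T$.} We show by induction that, on $\Gamma$, for every $k \geq 0$,
\begin{equation} \label{ind1}
\big|\tau_{k}(Z_{t}) - \tau_{k}(Z_{T_{k-1}}) - (t - T_{k-1})\big| \leq D_{k} \qquad \mbox{for all } t \in J_{k-1},
\end{equation}
and
\begin{equation} \label{ind2}
\big|\tau_{k}(Z_{T_{k}}) + p_{k}/8\big| \leq p_{k}/100.
\end{equation}
For any $k$ and any $t \in J_{k-1}$, the definition of $D_{k}$ provides a real representative $s$ of $\theta_{k}(Z_{t})$ with
$$ \big|s - \tau_{k}(Z_{T_{k-1}}) - (t - T_{k-1})\big| \leq D_{k}. $$
To prove (\ref{ind1}), it suffices to check that $|s - \tau_{k-1}(Z_{t})| < p_{k}/2$, since then $s = \tau_{k}(Z_{t})$.

When $k = 0$, (a) and (b) give $|s| \leq p_{0}/8 + p_{0}/50 < p_{0}/2$, while (\ref{ind2}) is just (a). Let $k \geq 1$, and assume both statements for $k - 1$. Apply (\ref{ind1}) for $k-1$ at the two times $t$ and $T_{k-1}$, which belong to $J_{k-2}$. This gives
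$$ \big|\tau_{k-1}(Z_{t}) - \tau_{k-1}(Z_{T_{k-1}}) - (t - T_{k-1})\big| \leq 2D_{k-1}. $$
So by (c),
$$ |s - \tau_{k-1}(Z_{t})| \leq (p_{k}/2 - m_{k}) + D_{k} + 2D_{k-1} < p_{k}/2, $$
and (\ref{ind1}) holds for $k$. Next, by (\ref{ind2}) for $k-1$, the number (\ref{aim}) differs from $T_{k-1} + p_{k-1}/8$ by at most
$$ p_{k-1}/100 + p_{k}/2 + p_{k}/8 < p_{k-1}/16. $$
Hence $T_{k}$ is equal to (\ref{aim}). We may then use (b) to rewrite (\ref{ind1}) as
\begin{equation} \label{centre}
\big|\tau_{k}(Z_{t}) - (t - T_{k} - p_{k}/8)\big| \leq p_{k}/100 \qquad \mbox{for all } t \in J_{k-1}.
\end{equation}
Taking $t = T_{k}$ gives (\ref{ind2}), and the induction is complete.

Now $T_{k} + p_{k}/8$ is the midpoint of $J_{k}$. By (\ref{tail}) and (\ref{centre}), for all $k \geq 1$ we have
$$ |\tau(Z_{t})| \leq \frac{p_{k}}{8} + \frac{p_{k}}{50} \ \mbox{ on } J_{k}, \qquad\quad |\tau(Z_{t})| \geq \frac{p_{k}}{8} - \frac{p_{k}}{50} \ \mbox{ on } J_{k-1} \setminus J_{k}. $$
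The first inequality shows that $Z_{T} \in F$. The second shows that $Z_{t} \notin F$ for every other $t \in J_{0}$.

\vspace{5pt}

{\it Step 5: conclusion.} By Fubini's theorem, we can fix the values of all the $g_{k}$ and $\omega_{k}$ in such a way that $\Gamma$ still has positive probability. Then $F$ is a deterministic Borel set, and $T > 0$ is a bounded stopping time. On $\Gamma$, the process stays out of $F$ for a positive length of time after $T$. By the strong Markov property, this has probability zero on the event $\{Z_{T} \in F^{r}\}$. Hence the law of $Z_{T}$ charges the semipolar set $F \setminus F^{r}$, and by inner regularity it charges a compact subset $K$ of that set. So $K$ is semipolar, and it is hit with positive probability. Since the law of $Z_{0}$ is absolutely continuous, $K$ is not essentially polar.
\end{proof}

{\bf Remark.} Taking $\lambda_{k} = 2^{k}$, we see that (H) fails whenever $\Delta(\lambda) = O(\lambda/(\log \lambda)^{s})$ for some $s > 2$. No smooth structure was used in this section, so the theorem holds on all second countable locally compact groups.

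\section{Euclidean Space and Getoor's Conjecture}

In this section $G = \Rd$. We will need the following result of Rao (\cite{Rao}, Theorem 1, combined with the characterisation of (H) by regularity of bounded potentials; see also \cite{HSZ}). Suppose that $Y$ has resolvent densities and that (H) fails. Then there is a finite measure $\mu$ such that
\begin{equation} \label{rao}
I(\lambda) = \int_{\Rd} \re\left(\frac{1}{\lambda + \psi(\xi)}\right)|\widehat{\mu}(\xi)|^{2}\, d\xi
\end{equation}
is finite at $\lambda = 1$, and converges to a limit $I_{\infty} \in (0, \infty)$ as $\lambda \rightarrow \infty$.

\begin{theorem} \label{two}
Let $Y$ be a L\'{e}vy process in $\Rd$, and define $a_{k}$ by (\ref{ak}).
\begin{itemize}
\item[i)] If $\sum_{k}\sqrt{a_{k}} < \infty$, then (H) fails.
\item[ii)] If $\sum_{k}a_{k} = \infty$ and $Y$ has resolvent densities, then (H) holds.
\end{itemize}
\end{theorem}

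\begin{proof}
i) For large $k$, choose $\xi_{k}$ with $2^{k} < |\psi(\xi_{k})| \leq 2^{k+1}$ and $\re\psi(\xi_{k}) \leq (a_{k} + 2^{-k})|\psi(\xi_{k})|$. Replacing $\xi_{k}$ by $-\xi_{k}$ if necessary, we have $\lambda_{k} := -\im\psi(\xi_{k}) \asymp 2^{k}$. By (\ref{char}), $\Delta(\lambda_{k}) \leq \re\psi(\xi_{k})$, and so (\ref{cond}) holds.

ii) Suppose that (H) fails. Take $\mu$ as in (\ref{rao}), and let $m$ be the image of $|\widehat{\mu}(\xi)|^{2}d\xi$ under $\psi$. This is a measure on the closed right half--plane. The integral
$$ R(\lambda) = \int \frac{\re z}{|\lambda + z|^{2}}\, m(dz) $$
is finite at $\lambda = 1$, and tends to zero as $\lambda \rightarrow \infty$ by dominated convergence. We have $I(\lambda) - R(\lambda) = \int \lambda|\lambda + z|^{-2}m(dz)$ and
$$ 0 \leq \frac{\lambda}{\lambda^{2} + |z|^{2}} - \frac{\lambda}{|\lambda + z|^{2}} \leq \frac{2\re z}{|\lambda + z|^{2}}. $$
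Therefore $\int (\lambda^{2} + |z|^{2})^{-1}m(dz) \sim I_{\infty}/\lambda$. Karamata's Tauberian theorem for Stieltjes transforms (\cite{BGT}, Theorem 1.7.4), in the variables $\lambda^{2}$ and $|z|^{2}$, now gives $m(|z| \leq r) \sim 2I_{\infty}r/\pi$ as $r \rightarrow \infty$. So $m(2^{k} < |z| \leq 2^{k+1}) \asymp 2^{k}$ for large $k$, and the contribution of this annulus to $R(1)$ is at least a constant multiple of $a_{k}$. Hence $\sum_{k}a_{k} < \infty$.
\end{proof}

Before turning to the counterexamples, we show that Getoor's prediction is correct for unimodal L\'{e}vy measures on the line. For special subordinators this is known \cite{HSZ}.

\begin{theorem} \label{unimodal}
Let $Y$ be a real L\'{e}vy process. Suppose that the image of its L\'{e}vy measure under $y \mapsto |y|$ has a non--increasing density on some interval $(0, r_{0})$. Then (H) fails if and only if $Y$ has bounded variation and non--zero drift.
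\end{theorem}

\begin{proof}
For a process of bounded variation with non--zero drift, points are thin but not polar (see \cite{Sa}, section 43), so (H) fails. Conversely, suppose that (H) fails. Let $(b, \sigma^{2}, \nu)$ be the characteristics, with truncation at $|y| = 1$. If $\sigma = 0$ and $\nu$ is finite, then the drift is non--zero, since otherwise every point would be regular for itself. In all other cases $Y$ has transition densities (\cite{Sa}, Theorem 27.7), and so $\sum_{k}a_{k} < \infty$ by Theorem \ref{two}.

For $\xi \geq 1$, put
$$ h(\xi) = 1 + \sigma^{2}\xi^{2} + \int \min(1, \xi^{2}y^{2})\,\nu(dy), \qquad b(\xi) = b - \int_{1/\xi < |y| \leq 1} y\,\nu(dy). $$
Then
\begin{equation} \label{bh}
|\psi(\xi) + i\xi b(\xi)| \leq 2h(\xi), \qquad\quad |b(\xi') - b(\xi)| \leq \frac{h(\xi')}{\xi} \ \ \mbox{ if } \xi' \geq \xi.
\end{equation}
A non--increasing density on $(0, r_{0})$ is a mixture of indicator functions of intervals $(0,s)$. For an absolute constant $c > 0$ we have
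$$ \int_{0}^{s}(1 - \cos \xi y)\,dy = s\left(1 - \frac{\sin \xi s}{\xi s}\right) \geq c\int_{0}^{s}\min(1, \xi^{2}y^{2})\,dy. $$
It follows that $h = O(1 + \re\psi)$.

We can therefore choose $\xi_{k} \rightarrow \infty$ with $|\psi(\xi_{k})| \asymp 2^{k}$ and $h(\xi_{k}) \leq \epsilon_{k}2^{k}$, where $\sum_{k}\epsilon_{k} < \infty$. By the first estimate in (\ref{bh}), $\xi_{k}|b(\xi_{k})| \asymp 2^{k}$ for large $k$. Apply the second estimate with $\xi$ the smaller and $\xi'$ the larger of $\xi_{k}$ and $\xi_{k+1}$. It gives $b(\xi')/b(\xi) = 1 + O(\epsilon_{k} + \epsilon_{k+1})$. So $b(\xi_{k})$ converges to a finite limit $b_{\infty} \neq 0$, and $\xi_{k} \asymp 2^{k}$.

Since $h(t\xi) \leq \max(1, t^{2})h(\xi)$, we deduce that $\sum_{k}2^{-k}h(2^{k}) < \infty$. This forces $\sigma = 0$. It also forces $\int_{|y| \leq 1}|y|\,\nu(dy) < \infty$, because $\sum_{k \geq 0}2^{-k}\min(1, 4^{k}y^{2}) \geq |y|/2$ when $|y| \leq 1$. Thus $Y$ has bounded variation, and its drift is $b_{\infty}$.
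\end{proof}

Without monotonicity, the jumps can lie on or near lattices, and these jumps are invisible at frequencies in the dual lattice. The smaller jumps then imitate a drift. To exploit this, fix
$$ 1 \leq \beta < 2, \qquad 0 < \alpha < 2 - \beta, \qquad \beta - 1 < \gamma < 1 - \alpha, $$
and choose an integer $M \geq 2$ such that
\begin{equation} \label{Mcond}
2\gamma/M < 1 + \gamma - \beta \qquad \mbox{and} \qquad \beta/M < 1 - \gamma.
\end{equation}
For $k \geq 1$ put $r_{k} = 2^{-M^{k}}$ and $c_{k} = r_{k}^{\gamma/M}$, so that $r_{k+1} = r_{k}^{M}$ and $c_{k+1} = r_{k}^{\gamma}$. Let $\chi_{k}$ be any probability measure on $[r_{k}, r_{k} + r_{k}^{2}r_{k+1}]$, and let $\kappa \in \{0,1\}$. Since $\sum_{k} c_{k}$ and $\sum_{k} r_{k}^{2-\beta}$ converge,
\begin{equation} \label{psi0}
\psi_{0}(\xi) = \sum_{k \geq 1}\int \Big( c_{k}r_{k}^{-1}(1 - e^{i\xi y}) + \kappa\, r_{k}^{-\beta}(1 - \cos \xi y) \Big)\chi_{k}(dy)
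\end{equation}
is a characteristic exponent. If $\kappa = 0$, it belongs to a subordinator without drift. The measure (\ref{explicit}) is the case $\kappa = 0$, $\beta = 1$, $\gamma = 1/2$, $M = 4$, $\chi_{k} = \delta_{r_{k}}$, for which any $\alpha < 1/2$ is allowed.

\begin{lemma} \label{lattice}
There are positive sequences $\xi_{n} \rightarrow \infty$ and $\lambda_{n} \rightarrow \infty$ such that $\lambda_{n+1}/\lambda_{n}$ is bounded and
$$ \sum_{n}\left(\frac{|\psi_{0}(\xi_{n}) + i\lambda_{n}| + \xi_{n}^{\alpha}}{\lambda_{n}}\right)^{1/2} < \infty. $$
\end{lemma}

\begin{proof}
Put $\Lambda_{k} = c_{k+1}/r_{k} = r_{k}^{\gamma - 1}$, which increases to infinity. For each large $k$, and each integer $l \geq 0$ with $2^{l}\Lambda_{k} \leq \Lambda_{k+1}$, consider the pair
$$ \xi = \frac{2\pi\, 2^{l}}{r_{k}}, \qquad \lambda = \xi\sum_{j > k}c_{j}. $$
We list these pairs in the lexicographic order of $(k,l)$. We have $\lambda \asymp \xi c_{k+1} \asymp 2^{l}\Lambda_{k}$, so $\lambda$ tends to infinity and its successive ratios are bounded. Moreover
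\begin{equation} \label{range}
r_{k}^{-1} \leq \xi \leq 2\pi\, r_{k+1}^{\gamma - 1 - \gamma/M},
\end{equation}
and in particular $\xi r_{k+1} \leq 1$ for large $k$.

Suppose first that $\chi_{j} = \delta_{r_{j}}$ for all $j$. The terms of (\ref{psi0}) with index $j \leq k$ vanish, because $\xi r_{j} \in 2\pi\Z$. Applying Taylor's theorem to the remaining terms, and using $c_{j}r_{j} \leq r_{j}^{2-\beta}$, we find that
$$ |\psi_{0}(\xi) + i\lambda| \leq \xi^{2}\sum_{j > k}r_{j}^{2-\beta} = O(\xi^{2}r_{k+1}^{2-\beta}). $$
Passing to general $\chi_{j}$ changes $\psi_{0}(\xi)$ by at most
$$ \sum_{j}2r_{j}^{-\beta}\min(2,\ \xi r_{j}^{2}r_{j+1}) \leq 4\sum_{j < k}r_{j}^{-\beta} + 2\xi\sum_{j \geq k}r_{j+1} = O(r_{k}^{-\beta/M}). $$
We divide by $\lambda \asymp \xi c_{k+1}$ and use (\ref{range}) to obtain
$$ \frac{|\psi_{0}(\xi) + i\lambda| + \xi^{\alpha}}{\lambda} = O\Big(r_{k+1}^{1 + \gamma - \beta - 2\gamma/M} + r_{k}^{1 - \gamma - \beta/M} + r_{k}^{1 - \alpha - \gamma}\Big). $$
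All three exponents are positive, by (\ref{Mcond}) and the choice of $\gamma$. So the right hand side is $O(r_{k}^{\eta})$ for some $\eta > 0$. For each $k$ there are at most $1 + M^{k+1}$ values of $l$, and $\sum_{k}M^{k+1}r_{k}^{\eta/2} < \infty$.
\end{proof}

\begin{theorem} \label{getoor}
Hunt's hypothesis (H) fails for each of the following.
\begin{itemize}
\item[i)] The subordinator without drift whose L\'{e}vy measure is (\ref{explicit}).
\item[ii)] For each $\alpha \in (0,1)$, some subordinator without drift that has $C^{\infty}$ transition densities, and whose L\'{e}vy measure has a $C^{\infty}$ density bounded below by $y^{-1-\alpha}$ on $(0, \infty)$.
\item[iii)] For each $\beta \in [1,2)$, some real L\'{e}vy process of unbounded variation that has $C^{\infty}$ transition densities and upper Blumenthal--Getoor index $\beta$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{lattice}, (\ref{char}) and Theorem \ref{main}, (H) fails for the exponent $\psi_{0} + \psi_{1}$ whenever $\psi_{1}$ is an exponent with $|\psi_{1}(\xi)| = O(|\xi|^{\alpha})$ at infinity. For (i), take $\psi_{1} = 0$. For (ii) and (iii), let $\psi_{1}$ be the exponent of the stable subordinator with L\'{e}vy density $y^{-1-\alpha}$. Then $\re(\psi_{0} + \psi_{1}) \geq c|\xi|^{\alpha}$ for some $c > 0$, so there are $C^{\infty}$ transition densities. In (ii), take $\beta = 1$ and $\kappa = 0$, and let each $\chi_{k}$ have a smooth density. In (iii), take $\kappa = 1$ and any $\alpha \in (0, 2 - \beta)$. Then $\int_{|y| \leq 1}|y|^{s}\nu(dy)$ is finite if and only if $s > \beta$.
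\end{proof}

In view of \cite{BG2}, the bounded maximum principle for potentials fails for the processes in (ii) and (iii). In two dimensions there is no need for lattices, because the co--ordinates can take turns to supply the clocks.

\begin{theorem} \label{product}
There are independent subordinators $S^{1}$ and $S^{2}$, without drift and with completely monotone L\'{e}vy densities, such that both satisfy (H) but $(S^{1}, S^{2})$ does not.
\end{theorem}

\begin{proof}
For $k \geq 1$, put $n_{k} = 2^{k^{2}}$ and $s_{k} = 4^{-k^{2}}$. Let $S^{q}$ have L\'{e}vy density $\sum_{k} n_{k}s_{k}^{-1}e^{-y/s_{k}}$, summed over those $k$ that have the same parity as $q$. Its exponent is the corresponding sum
$$ \phi_{q}(\xi) = \sum_{k} n_{k}\,\frac{-is_{k}\xi}{1 - is_{k}\xi}. $$
Both processes satisfy (H) by Theorem \ref{unimodal}.

Given a large integer $l$, define $k$ by $(k-1)(k-2) \leq l < k(k-1)$, and let $q$ have the parity of $k$. Put $\xi = 2^{l}/(n_{k}s_{k})$ and $\lambda_{l} = \xi\sum_{j} n_{j}s_{j}$, where the sum is over $j = k, k+2, \ldots$. Then $2^{l} \leq \lambda_{l} \leq 2^{l+1}$. In $\phi_{q}(\xi)$, a term with index $j < k$ has modulus at most $n_{j}$, and a term with index $j \geq k$ differs from $-in_{j}s_{j}\xi$ by at most $n_{j}s_{j}^{2}\xi^{2}$. We apply (\ref{char}) at the point of $\R^{2}$ whose $q$th co--ordinate is $\xi$ and whose other co--ordinate is zero. This gives
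$$ \frac{\Delta(\lambda_{l})}{\lambda_{l}} \leq \frac{2n_{k-2}}{2^{l}} + \frac{2 \cdot 2^{l}}{n_{k}} \leq 10 \cdot 2^{-k}. $$
There are fewer than $2k$ values of $l$ for each $k$, so (\ref{cond}) holds.
\end{proof}

The processes $(S^{1}, 0)$ and $(0, S^{2})$ move along lines, and so satisfy (H) in $\R^{2}$. Hence Theorem \ref{product} also shows that (H) is not preserved by sums of independent L\'{e}vy processes.

\section{Jump Processes and Diffusions on Lie Groups}

In this section we apply Theorem \ref{main} with $U$ the right regular representation on $L^{2}(G)$. First we show that counterexamples without drift exist on every Lie group of positive dimension, and that they may be taken to jump in all directions. Let $|y|$ be the distance from $e$ to $y$ in a left invariant Riemannian metric, with $|y| = \infty$ off the component of $e$.

\begin{theorem} \label{lie}
Let $W$ be a non--zero element of $\g$, and let $\nu_{0}$ be given by (\ref{explicit}). Let $\nu_{1}$ be any L\'{e}vy measure on $G$ such that $\int \min(1, |y|)^{\alpha}\nu_{1}(dy) < \infty$ for some $\alpha \in (0, 1/2)$. Then (H) fails for the process with generator
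$$ Af(x) = \int_{0}^{\infty}\big(f(x\exp sW) - f(x)\big)\nu_{0}(ds) + \int_{G}\big(f(xy) - f(x)\big)\nu_{1}(dy). $$
\end{theorem}

\begin{proof}
On a small open set $O$ there is a smooth real function $h$ with $Wh = 1$. Fix $\varphi \in C_{c}^{\infty}(O)$ with $\|\varphi\|_{2} = 1$, and put $v = \varphi e^{i\xi h}$, where $\xi \geq 1$. For small $s$, the function $h$ increases by exactly $s$ under translation by $\exp sW$ near the support of $\varphi$. So, with constants that do not depend on $\xi$,
$$ \|U(\exp sW)v - e^{i\xi s}v\|_{2} = O(\min(1,s)). $$
Also $\|U(y)v - v\|_{2} = O(\min(1, \xi|y|)) = O(\xi^{\alpha}\min(1,|y|)^{\alpha})$. Integrating these estimates gives $\|Av + \psi_{0}(\xi)v\|_{2} = O(\xi^{\alpha})$, where $\psi_{0}$ is the exponent of the subordinator in Theorem \ref{getoor}(i). Thus $\Delta(\lambda) \leq |\psi_{0}(\xi) + i\lambda| + O(\xi^{\alpha})$, and the result follows from Lemma \ref{lattice} and Theorem \ref{main}.
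\end{proof}

Finally we consider diffusions. On $\Rd$, a Brownian motion with drift satisfies (H) exactly when the drift lies in the range of the covariance matrix (see e.g.\ \cite{HS1}). On a general Lie group, one bracket is allowed, and no more.

\begin{theorem} \label{diff}
Let $A = W_{0} + \sum_{j=1}^{m}W_{j}^{2}$, where $W_{0}, \ldots, W_{m} \in \g$, and let $\vv$ be the linear span of $W_{1}, \ldots, W_{m}$. Then (H) holds if and only if $W_{0} \in \vv + [\vv, \vv]$.
\end{theorem}

\begin{proof}
Suppose that $W_{0} \in \vv + [\vv, \vv]$. The process remains in a left coset of the connected Lie subgroup whose Lie algebra is generated by $\vv$, and a semipolar set meets each coset in a semipolar set. So we may assume that $G$ is this subgroup. Then there are transition densities, by H\"{o}rmander's theorem, and so essentially polar sets are polar. Left invariant vector fields are skew--symmetric in $L^{2}(G)$. Hence, for smooth vectors $u$ and $v$, we have $-\re\la Au, u \ra = \sum_{j \geq 1}\|W_{j}u\|^{2}$ and
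$$ \la [W_{j}, W_{k}]u, v \ra = \la W_{j}u, W_{k}v \ra - \la W_{k}u, W_{j}v \ra. $$
It follows that the sector condition
$$ |\la Au, v \ra| \leq C\, \big(\re\la u - Au, u \ra\big)^{1/2}\big(\re\la v - Av, v \ra\big)^{1/2} $$
holds on a core. Silverstein's theorem \cite{Sil} (see also \cite{Fit}) says that under this condition every semipolar set is essentially polar. So (H) holds.

Now suppose that $W_{0} \notin \vv + [\vv, \vv]$. Choose a linear functional $\ell$ on $\g$ that vanishes on $\vv + [\vv, \vv]$ and has $\ell(W_{0}) = 1$. We work in exponential co--ordinates $x \in \g$ near $0$, in which $W \in \g$ is the vector field $W + \frac{1}{2}[x, W] + O(|x|^{2})$. Write $x = x' + x''$, where $x' \in \vv$ and $x''$ lies in a fixed complement of $\vv$. Let $B_{r} = \{|x'| \leq r,\ |x''| \leq r^{2}\}$, fix a non--zero smooth function $\varphi$ supported in $B_{1}$, and put $\varphi_{r}(x) = \varphi(x'/r + x''/r^{2})$.

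For $j \geq 1$, the component of the vector field $W_{j}$ along the complement is $O(r)$ on $B_{r}$. Also $\ell([x', W_{j}]) = 0$, and $W_{j}^{2}\ell$ vanishes at $0$. So on $B_{r}$, as $r \rightarrow 0$,
$$ W_{j}\varphi_{r} = O(r^{-1}), \quad A\varphi_{r} = O(r^{-2}), \quad W_{j}\ell = O(r^{2}), \quad A\ell = 1 + O(r). $$
For $v = \varphi_{r}e^{i\lambda\ell}$, we compute that
$$ e^{-i\lambda\ell}(A - i\lambda)v = A\varphi_{r} + i\lambda(A\ell - 1)\varphi_{r} + \sum_{j=1}^{m}\Big(2i\lambda\, W_{j}\ell\; W_{j}\varphi_{r} - \lambda^{2}(W_{j}\ell)^{2}\varphi_{r}\Big). $$
This is supported in $B_{r}$, where it is $O(r^{-2} + \lambda r + \lambda^{2}r^{4})$. Moreover $\|v\|_{2}^{2}$ is comparable to the volume of $B_{r}$. Taking $r = \lambda^{-1/3}$ gives $\Delta(\lambda) = O(\lambda^{2/3})$, and so (H) fails by Theorem \ref{main}.
\end{proof}

It would be interesting to know whether the exponent $1/2$ in (\ref{cond}) can be increased. It cannot be taken greater than $1$: the asymmetric Cauchy processes on the line have $a_{k} \asymp 1/k$, and they satisfy (H) by Theorem \ref{two}.

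\end{document}
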